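\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bK}{\bar{K}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\Hol}{\mathrm{Hol}_{surj}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Tr}{\mathrm{Tr}}
\begin{document}
\begin{center}
{\Large \bf Rigidity of surjective holomorphic maps}

\medskip
{\Large \bf to manifolds without torus fibrations}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\section{Introduction}

Let $Y$ be a complex projective manifold and $X$ a normal compact
complex variety. The surjective holomorphic maps $f:X\to Y$ form a
complex space $\Hol(X,Y)$, with Zariski tangent space
$H^0(X,f^*T(Y))$ at $f$. We call $Y$ {\it target rigid} if every such
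$f$, for every $X$, is a composition of $h:X\to Z$ and a finite \'etale
cover $g:Z\to Y$ such that the natural map
$$H^0(Z,T(Z))\longrightarrow H^0(X,f^*T(Y))$$
is an isomorphism. Extending [KSW], Hwang [H1] established this
property for compact K\"ahler manifolds with $c_1=0$. For projective
manifolds it was generalized in [HKP]; see [HP] for further K\"ahler
cases.

\medskip
{\bf Theorem 0 (Hwang-Kebekus-Peternell)} {\it A projective manifold
which is not uniruled is target rigid.}

\medskip
Projective space is not target rigid, and one would like to know which
uniruled manifolds are. Kebekus and Peternell [KP] reduced the study of
deformations of $f$ to those along the fibers of the rational quotient
of $Y$. This gives no information when $Y$ is rationally connected.
There, rigidity has been proved for large classes of Fano manifolds of
Picard number 1 ([HM1], [HM2], [H2], [H4]) and for certain blow-ups of
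projective spaces ([H3], [FH]). These results depend on the biregular
geometry of the particular target.

We give a birational criterion, with no restriction on the Picard
number or on the minimal rational curves. A {\it torus fibration} on
$Y$ is a dominant rational map $Y\dashrightarrow W$ whose generic fiber
is birational, over $\C(W)$, to a torsor under an algebraic torus of
positive dimension. Thus its general fiber is birational to
$(\C^*)^r$. Ruled varieties and conic bundles have torus fibrations.

\medskip
{\bf Theorem 1} {\it Let $Y$ be a projective manifold. If no finite
\'etale cover of $Y$ has a torus fibration, then $Y$ is target rigid.}

\medskip
A variety with a torus fibration is uniruled, so Theorem 1 contains
Theorem 0. In Theorem 1 the cover $Z$ is not ruled, so
$\mathrm{Aut}^0(Z)$ is an abelian variety ([M], [R]). The map
$a\mapsto g\circ a\circ h$ from $\mathrm{Aut}^0(Z)$ to $\Hol(X,Y)$ is
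bijective on all Zariski tangent spaces. If $\mathrm{Aut}^0(Z)$ is
non-trivial, then $b_1(Z)>0$ and $Z$ has a vector field without zeros.
This gives the following.

\medskip
{\bf Corollary 1} {\it For $Y$ as in Theorem 1, every connected
component of $\Hol(X,Y)$ is smooth and has an abelian variety as a
finite \'etale cover. If $\pi_1(Y)$ is finite, or some Chern number of
$Y$ is non-zero, then $\Hol(X,Y)$ is discrete and reduced.}

\medskip
A torus fibration over a base of positive dimension yields a Mori fiber
space over a base of positive dimension, by [BCHM]. A torus fibration
over a point means that $Y$ is rational. As rationally connected
manifolds are simply connected, we obtain the next corollary.

\medskip
{\bf Corollary 2} {\it Let $Y$ be a rationally connected projective
manifold of dimension at least 2 which is not birational to a Mori
fiber space over a base of positive dimension. Then
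$H^0(X,f^*T(Y))=0$ for every surjective $f:X\to Y$. This applies to
every smooth projective model of a birationally rigid Fano variety,
singular or not.}

\medskip
In dimension 3 we can also treat conic bundles, and `uniruled' in
Theorem 0 becomes `ruled'.

\medskip
{\bf Theorem 2} {\it Let $Y$ be a smooth projective threefold. If no
finite \'etale cover of $Y$ is ruled, then $Y$ is target rigid.}

\medskip
Every ruled variety has a model $\PP^1\times Y'$, and a double cover of
the first factor shows that this model is not target rigid. A ruled
rationally connected threefold is rational. Thus for rationally
connected threefolds the criterion is exact.

\medskip
{\bf Corollary 3} {\it A rationally connected threefold is irrational
if and only if $\Hol(X,Y)$ is discrete for all $X$ and all its smooth
projective models $Y$.}

\medskip
We do not know whether Theorem 2 holds in higher dimensions.

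As in [H1], we regard a section of $f^*T(Y)$ as a multivalued vector
field on $Y$ and ask whether it can ramify. The positivity of the dual
of $f_*\cO_X$ is used as in [HKP] and [KP]. The comparison of two
branches along a minimal rational curve, in Step 1 of Section 3, is due
to Hwang and Mok; we follow [H2] and [H4]. What we add is a way to make
minimal rational curves tangent to the foliation generated by the
branches (Lemmas 4 and 5), and two constructions of algebraic groups,
according as these curves miss the branch divisor or meet it.

\section{Multivalued vector fields}

Put $K=\C(Y)$, fix an algebraic closure $\bK$, and let
$\Gamma=\Gal(\bK/K)$. If the function field $K_W$ of a variety $W$ is
given inside $\bK$, we write $\bK_W$ for its algebraic closure there.
Unless it is said to live on a specified manifold, a {\it vector field}
is a $\C$-derivation of $\bK$. This is the same as a rational section
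of $f^*T(Y)$ on some normal finite cover $f:X\to Y$. It is {\it
regular} if this section is holomorphic. Its conjugates under $\Gamma$
are its branches. A {\it system} is a non-zero finite-dimensional
$\Gamma$-stable complex vector space of regular vector fields.

A {\it place} is a valuation $v$ of $\bK$ extending the valuation of a
prime divisor $D\subset Y$. We write $|\cdot|$ for its absolute value
and $I_v\subset\Gamma$ for its inertia group. An element of $\bK$ with
$|g|\le 1$ at all places is constant. Let $y,z_2,\dots,z_n$ be
coordinates at a general point of $D=\{y=0\}$. Expansion in Puiseux
series in $y$ shows that
$$\|\sigma\|:=\sup_{g\ne0}|\sigma(g)/g|
=\max\{|\sigma(y)/y|,|\sigma(z_2)|,\dots,|\sigma(z_n)|\}.$$
We say that $\sigma$ is {\it bounded} at $v$ if $\|\sigma\|\le1$, and
{\it small} if $\|\sigma\|<1$. For example, $\sqrt{y}\,\partial_y$ is
regular along $D$ but unbounded. A system is bounded at $v$ if all its
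elements are. It is {\it ramified} if some $I_v$ acts non-trivially on
it.

\medskip
{\bf Lemma 1} {\it Let $\sigma$ be a regular vector field and $v$ a
place.

(1) If $\sigma$ is bounded and $\gamma\in I_v$, then
$\gamma\sigma-\sigma$ is small.

(2) If $\sigma$ kills a subfield on which $v$ is non-trivial, then
$\sigma$ is bounded.

(3) If $\sigma$ is unbounded, no non-zero small vector field commutes
with $\sigma$.}

\medskip
{\it Proof}. (1) holds because $\gamma$ acts trivially on the residue
field. For (2), let $\sigma(g)=0$ and $|g|=|y|^r$ with $r\ne0$. Then
$0=\sigma(g)/g=(r+\epsilon)\sigma(y)/y+\beta$ with $|\epsilon|<1$ and
$|\beta|\le1$.

For (3), let $\zeta$ be small and commute with $\sigma$. On a cover
where both are defined, work near a general point of the divisor
$R=\{x=0\}$ determined by $v$. The function $\sigma(x)$ has order
$-a\le0$ along $R$, so $x^a\sigma$ is holomorphic and transversal to
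$R$. Thus we can choose local coordinates $x,z_2,\dots,z_n$ with
$\sigma(z_j)=0$, and a function $t$ vanishing on $R$ with
$\sigma(t)=1$. The functions $\zeta(z_j)$ and $\zeta(t)$ are first
integrals of $\sigma$ which vanish on $R$. So they are zero, and
$\zeta=0$. $\Box$

\medskip
Call a vector field $\zeta$ {\it additive} if the power series
$\exp(t\zeta)g$ lies in $\bK(t)$ for every $g\in K$.

\medskip
{\bf Lemma 2} {\it If a non-zero additive vector field commutes with
all its conjugates, then $Y$ is ruled.}

\medskip
{\it Proof}. Let $\zeta_j$ be the conjugates. The field $K'$ generated
by $K$ and all $\zeta_j(K)$ is finite and Galois over $K$, and is
preserved by the $\zeta_j$. Since
$\exp(t\zeta_i)\zeta_j(g)=\zeta_j(\exp(t\zeta_i)g)$, the homomorphism
$\exp(t\zeta_i)$ sends $K'$ into $K'[[t]]\cap\bK(t)\subset K'(t)$. So
the $\zeta_j$ integrate to a birational action of a vector group. Let
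$K_0\subset K'$ be its field of invariants. By [R],
$K'=K_0(x_1,\dots,x_r)$ with $r>0$, where the group translates the
$x_i$. The space
$$\{g\in K' : \zeta_j(g)\in K_0 \mbox{ for all } j\}
=K_0\oplus K_0x_1\oplus\dots\oplus K_0x_r$$
is stable under $\Gal(K'/K)$. By averaging, $K_0$ has a stable
complement in it. Scalar multiplication on this complement is a
birational $\C^*$-action commuting with $\Gal(K'/K)$. It descends to a
non-trivial birational action on $Y$, so $Y$ is ruled. $\Box$

\medskip
{\bf Lemma 3} {\it Suppose $Y$ is not ruled and $V$ is a ramified
system. Then there is a place $v$ such that $V$ is unbounded at $v$ and
$I_v$ acts non-trivially on $V$.}

\medskip
{\it Proof}. Suppose not. Let $X\to Y$ be the normal Galois cover
defined by the kernel of the action of $\Gamma$ on $V$. Then $V$
consists of holomorphic vector fields on $X$ tangent to the
ramification divisor. So it lies in the Lie algebra of the identity
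component $A$ of the stabilizer of this divisor in $\mathrm{Aut}(X)$.
By Lemma 1 (1), a non-zero element of $V$ is small along some component
$R$ of the divisor. Hence the normal subgroup of $A$ acting trivially
on $R$ and on its generic normal line has positive dimension. This
subgroup is unipotent, since it fixes a smooth point of $X$ and acts
unipotently on the tangent space there. Thus the largest connected
normal unipotent subgroup of $A$ is non-trivial. Its center is a vector
group normalized by the Galois group, which contradicts Lemma 2.
$\Box$

\medskip
A regular vector field need not stay regular when we blow up a
submanifold to which it is tangent. The next lemma says that first
integrals can nevertheless be resolved.

\medskip
{\bf Lemma 4} {\it Let $\pi:Y\dashrightarrow S$ be a dominant rational
map to a projective variety. There is a birational morphism
$\rho:Y'\to Y$ from a projective manifold such that $\pi\circ\rho$ is a
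morphism and every regular vector field killing $K_S$ is regular on
$Y'$.}

\medskip
{\it Proof}. Let $\rho$ be the functorial principalization ([K2, 3.35])
of the base ideal $I=(s_0,\dots,s_m)$ of $\pi$, where the $s_i$ have no
common factor. If a local holomorphic vector field $\zeta$ on $Y$ kills
$K_S$, then $\zeta(s_i)=cs_i$ for all $i$, with $c$ holomorphic. Its
flow preserves $I$, so $\zeta$ lifts holomorphically to $Y'$. The same
holds with holomorphic parameters.

Let $\sigma\in H^0(X,f^*T(Y))$ kill $K_S$, where $f$ is finite with
branch divisor $B$. Let $c:\DD\to Y'$ be a small disc with coordinate
$s$, transversal to an exceptional divisor at a general point. We must
show that the branches of $\sigma$ stay bounded in $T(Y')$ along $c$.
Expand a branch, as a section of $(\rho c)^*T(Y)$, in the form
$\sum_{j=0}^{e-1}s^{j/e}\theta_j(s)$. Then $\theta_j=\Tr(u\sigma)$,
where $u=s^{-j/e}/e$ on the $e$ sheets of $f$ through which this branch
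runs, and $u=0$ on the other sheets. The function $u$ is square
integrable with respect to Lebesgue measure on $\DD$.

Let $O\subset Y$ be a coordinate ball containing $\rho c(\DD)$. The
Stein manifold $\DD\times f^{-1}(O\setminus B)$ is \'etale over a
bounded domain, and $u$ is a function on the inverse image of the graph
of $\rho c$. By the Ohsawa-Takegoshi theorem in the form of [O], $u$
extends to a holomorphic function $\tilde u$ on this manifold, square
integrable for the pull-back of Lebesgue measure. So
$\Tr(\tilde u\sigma)$ is square integrable on
$\DD\times(O\setminus B)$. It extends to a holomorphic family of vector
fields on $O$ killing $K_S$. This family lifts to $Y'$. Restricting to
the graph, we see that $\theta_j$ is a holomorphic section of
$c^*T(Y')$. $\Box$

\medskip
{\bf Lemma 5} {\it Let $V$ be an irreducible ramified system. After
replacing $Y$ by a smooth birational model on which $V$ is still a
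ramified system, there is a morphism $\pi:Y\to S$ with rationally
connected general fibers of positive dimension, such that the Lie
algebra $\fl$ generated by $V$ spans $\ker d\pi$ at a general point.}

\medskip
{\it Proof}. Let $f:X\to Y$ be a Galois cover on which $V$ is defined
and $g:Z\to Y$ its maximal \'etale subcover. The trace gives
$f_*\cO_X=g_*\cO_Z\oplus\mathcal{Q}$, and $\mathcal{Q}^*$ is ample on a
general complete intersection curve $C$ by [KP, Theorem 4.1]. Since $V$
is irreducible and ramified, its trace to $Z$ is zero. So its elements
are homomorphisms $\mathcal{Q}^*\to T(Y)$, and the saturated subsheaf
$\mathcal{F}\subset T(Y)$ spanned by $V$ is ample on $C$. This remains
true when we enlarge $\mathcal{F}$ by the image of the bracket
$\bigwedge^2\mathcal{F}\to T(Y)/\mathcal{F}$ and saturate. Hence the
foliation spanned by $\fl$ is ample on $C$. By the theorem of Bogomolov
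and McQuillan ([BM], [KST, Theorem 1]), its general leaves are
algebraic and rationally connected. Now apply Lemma 4. $\Box$

\medskip
The last lemma is an estimate for multivalued fields of degree one on a
vector space. Let $k\supset\C$ be an algebraically closed field with a
non-trivial absolute value which is trivial on $\C$. Let $Q$ be a
$k$-vector space with $2\le\dim Q<\infty$. Extend the absolute value to
$\overline{k(Q)}$ so that the residue extension has transcendence
degree $\dim Q$, and define the norm of a $k$-derivation as above. The
partial derivatives with respect to a lift of a residual transcendence
basis are orthonormal, so the norm extends multiplicatively to
symmetric tensors. For $a\in Q$, let $\partial_a$ be the constant
vector field and put $\|a\|=\|\partial_a\|$. Assume that the Euler
field $\mathbf{e}$ has norm 1.

\medskip
{\bf Lemma 6} {\it Let $h^1,\dots,h^N$ be the conjugates of an
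algebraic vector field $h$ on $Q$ whose coefficients are integral over
$k[Q]$ and homogeneous of degree one. Suppose all $\|h^\nu\|\le1$. Let
$b\in Q$ be a value of $h$ at a point $a\ne0$.

(1) We have $\|b\|\le\|a\|$.

(2) If $\|h^\nu-\lambda^\nu\mathbf{e}\|<1$ for all $\nu$, with
$\lambda^\nu\in\overline{k(Q)}$, then $\|b-ca\|<\|a\|$ for some
$c\in k$.}

\medskip
{\it Proof}. We may assume $\|a\|=1$. The $r$-th elementary symmetric
function $\Pi_r$ of the $h^\nu$ is a symmetric tensor whose
coefficients are forms of degree $r$. Thus
$$\Pi_r(x+sa)=\exp(s\,\mathrm{ad}\,\partial_a)\Pi_r$$
is a polynomial in $s$ of degree at most $r$, and the coefficient of
$s^r$ is the constant tensor $\Pi_r(a)$. The operator
$\mathrm{ad}\,\partial_a$ does not increase norms. So
$\|\Pi_r(a)\|\le1$ for all $r$. These tensors are the elementary
symmetric functions of the values of $h$ at $a$, and (1) follows.

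For (2), denote reduction modulo elements of norm $<1$ by a bar. Let
$\epsilon_r$ be the elementary symmetric functions of the
$\bar\lambda^\nu$. The reduction of the polynomial above is
$$\bigl(\exp(s\bar\partial_a)\epsilon_r\bigr)\,
(\bar{\mathbf{e}}+s\bar\partial_a)^r .$$
Testing on $d\log\ell$, for a linear form $\ell$ vanishing at $a$,
shows that $\bar{\mathbf{e}}$ and $\bar\partial_a$ are linearly
independent. Since the degree in $s$ is at most $r$, the first factor
is independent of $s$. Hence the values of $h$ at $a$ reduce to the
$\bar\lambda^\nu\bar\partial_a$. This holds for every $a$ of norm 1. So
multiplication by $\bar\lambda^\nu$ preserves the space of reductions
of constant vector fields, which is finite-dimensional over the residue
field of $k$. Therefore $\bar\lambda^\nu$ lies in that field. $\Box$

\section{Proof of Theorem 1}

Suppose $Y$ is not target rigid. Take $f$ violating the definition. By
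Stein factorization we may assume that it is finite. Some section of
$f^*T(Y)$ is not defined on the maximal \'etale subcover of $f$. By
purity of the branch locus it is moved by an inertia group. So there is
an irreducible ramified system $V$. Finite \'etale covers, and the
existence of a ruling or a torus fibration on them, are birationally
invariant. Thus we may assume the conclusion of Lemma 5. We may also
assume that {\it $Y$ is not ruled}.

From now on $f:X\to Y$ is the normal Galois cover defined by the kernel
of the action of $\Gamma$ on $V$, and $B$ is its branch divisor. Among
the covering families of rational curves contracted by $\pi$, choose
one, $\cK$, of least degree for some polarization. It is a full
component of the space of rational curves of $Y$, and its members
through a general point form a proper family.

\medskip
{\bf Proposition 1} {\it Suppose a general member of $\cK$ is disjoint
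from $B$. Then there is a dominant rational map
$q:Y\dashrightarrow W$ over $S$, with irreducible general fibers and
contracting the general members of $\cK$, such that

(1) $V$ preserves $\bK_W$ and acts faithfully on it;

(2) a connected linear algebraic group over $K_W$ acts with a dense
orbit on a projective model of the generic fiber of $q$.}

\medskip
{\it Proof}. Among the free rational curves in $Y\setminus B$
contracted by $\pi$, take a family along which the ample part of $T(Y)$
has maximal rank $r$. Gluing two such curves at a general point and
smoothing shows that this ample part depends only on the point, and
contains the ample part along every other such curve. The members
through a general point sweep out a variety of dimension $r$ tangent to
this distribution (cf. [K1, IV.4]). So the distribution is tangent to
the irreducible fibers of a rational map $q$. Let
$Y^\circ\subset Y\setminus B$ be the open set where $q$ is a smooth
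morphism. Its general fiber $F^\circ$ contains complete very free
rational curves. Hence line bundles on $F^\circ$ have
finite-dimensional spaces of sections, and regular functions on
connected finite \'etale covers of $F^\circ$ are constant. Applying
this to $\sigma(g)$ for $\sigma\in V$ and $g\in K_W$, we see that $V$
preserves $\bK_W$.

Let $\tilde X$ be a resolution of $X$, isomorphic to it over $Y^\circ$,
on which $q\circ f$ is a morphism. The components of its general fibers
are rationally connected. So $H^1(\cO)=0$ on the part of $\tilde X$
over a small affine open subset of $W$. On this part, for any line
bundle $A$ on $Y$, each $\sigma\in V$ lifts to a section
$\tilde\sigma$ of the pull-back of the Atiyah bundle of $A$. That is,
$\sigma$ extends to a derivation of $A$.

Let $D$ be a component of $B$ dominating $W$, and $s$ the canonical
section of $A=\cO(D)$. The function $\tilde\sigma(s)/s$ is regular over
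$F^\circ$, so it belongs to $\bK_W$ and has no pole over $D$. This
means that $\sigma$ is bounded at the places over $D$. If $V$ killed
$K_W$, it would also be bounded over the other components of $B$ by
Lemma 1 (2), contrary to Lemma 3. Since $V$ is irreducible, (1)
follows.

By (1), $\Gal(\bK/K\bK_W)$ acts trivially on $V$. So $V$ and $\fl$ are
single-valued along the geometric generic fiber, which we now denote by
$F^\circ$. Let $\mathfrak{h}$ consist of the elements of
$\bK_W\cdot\fl$ which kill $\bK_W$. These are regular vector fields on
$F^\circ$. They span its tangent space at a general point, because
$\fl$ spans $\ker d\pi$. They lift to a very ample line bundle $A$, and
so act on the finite-dimensional space $H^0(F^\circ,A)$. Thus they are
projective vector fields tangent to the closure of $F^\circ$ in the
corresponding embedding. The identity component of the projective
automorphism group of this closure is defined over $K_W$ and has a
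dense orbit. $\Box$

\medskip
{\bf Proposition 2} {\it Suppose a general member of $\cK$ meets $B$.
Then a finite \'etale cover of $Y$ is birational to a $\PP^p$-bundle
$\cP\to M$, locally trivial in the \'etale topology, with $p\ge1$.}

\medskip
{\it Proof}. {\it Step 1. A web of projective spaces.} A general member
of $\cK$ is transversal to $B$, so $f$ has non-trivial monodromy along
it. Fix a general point of $Y$ and a component of the family of members
through it. The monodromy group is the same for all general curves in
this component. Let $\gamma$ belong to it and $\gamma\sigma\ne\sigma$,
$\sigma\in V$. Along such a curve, the image of $\sigma$ in the maximal
trivial quotient of $T(Y)$ is constant. So the value of
$\gamma\sigma-\sigma$ at the point lies in the ample part of $T(Y)$
along all these curves. It follows that the corresponding component of
the variety of minimal rational tangents is a cone, and hence is linear
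([H4, Proposition 2.1]; for any Picard number see [A, Theorem 2.4,
Proposition 2.6, Lemmas 4.2 and 4.3]).

By [A, Theorem 3.1], there are a $\PP^p$-bundle $\cP\to M$ and a
generically finite dominant morphism $\mu:\cP\to Y$ sending lines to
members of $\cK$. The points of a general fiber of $\mu$ correspond to
the components of the variety of minimal rational tangents. Both
$-K_{\cP}$ and $-\mu^*K_Y$ have degree $p+1$ on lines. So after
shrinking $M$, the map $\mu$ is \'etale. We must prove that
$K_{\cP}/K$ is unramified at every place.

Number the embeddings of $K_{\cP}$ in $\bK$ by $i=1,2,\dots$. The group
$\Gamma$ permutes these indices transitively. Objects attached to the
$i$-th embedding carry the index $i$, and we often omit the index 1.
Let $\mathcal{T}_i$ be the distribution tangent to the fibers of
$\cP_i\to M_i$. Then $\mathcal{T}_i\cap\mathcal{T}_j=0$ for $i\ne j$
(cf. [H2]). Indeed, otherwise the two leaves through a general point
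share a complete curve. Along this curve both distributions are ample
subbundles of $T(Y)$ with trivial quotient, so they coincide.

A regular vector field $\sigma$ preserves $\bK_{M_i}$, since for
$g\in K_{M_i}$ the function $\sigma(g)$ is regular on a finite cover of
a general fiber. Put $\Gamma_i=\Gal(\bK/K_{\cP_i}\bK_{M_i})$ and
$$V_i=\mathrm{span}\{\gamma\sigma-\sigma:\ \gamma\in\Gamma_i,\
\sigma\in V\}.$$
Then $V_i$ is non-zero, is tangent to $\mathcal{T}_i$, and has no
non-zero $\Gamma_i$-invariant. By irreducibility $V=\sum V_i$. A
bracket of elements of $V_i$ and $V_j$ kills both $K_{M_i}$ and
$K_{M_j}$. Hence
$$V_i\cap V_j=0,\qquad [V_i,V_j]=0\qquad(i\ne j).$$

\medskip
{\it Step 2. The shape of $V_1$.} Let $P=\PP(U)$ be the geometric
generic fiber of $\cP\to M$. Let $\varphi:\tilde P\to P$ be a
resolution of a finite cover on which $V_1$ is defined, and write
$\varphi_*K_{\tilde P/P}=\cO\oplus E$. The vanishing theorems of
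Grauert-Riemenschneider and Kawamata-Viehweg give $H^i(E(-1-i))=0$ for
$i>0$. So $E(-1)$ is globally generated, as in [L].

Each $\tau\in V_1$ defines a map $E\to T(P)$, $u\mapsto\Tr(u\tau)$.
Since $\Tr(\tau)=0$, duality shows that in codimension one $\tau$ is a
combination of sections of the image, with coefficients regular on the
cover. As $H^0(T(P)(-1))=U$, the sum of these images is the image of
$U_1\otimes\cO(1)\to T(P)$ for a subspace $0\ne U_1\subset U$. Let
$\cG_1$ be the distribution spanned by $V_1$. It is algebraically
integrable. Let $N$ be its space of leaves, and $\Lambda=\PP(L)$ the
closure of its geometric generic leaf, over $\bK_N$. There are two
cases.

In the {\it projective case}, $U_1=U$, $N=M$ and $\Lambda=P$.

In the {\it affine case}, $U_1\ne U$. Then $U_1$ is a hyperplane
$\{x_0=0\}$ of $L$. The map $U_1\otimes\cO(1)\to T(P)$ is injective, so
each $\tau\in V_1$ has a unique expression
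$$\tau=\sum h_a\partial_a, \eqno(1)$$
where $a$ runs over a basis of $U_1$ and
$h_a\in H^0(\varphi^*\cO(1))$.

If $V_1$ is bounded over a prime divisor $\{\Phi=0\}\subset P$, then
all $\Tr(u\tau)$ are tangent to it, so $\partial_a\Phi=0$ for
$a\in U_1$. Consequently:

\medskip
$(*)$ {\it $V_1$ is unbounded at the places over every prime divisor of
$\Lambda$ other than $\{x_0=0\}$. In the projective case there is no
exception.}

\medskip
{\it Step 3. Monodromy along $\Lambda$.} Let $v$ be a place where $V_1$
is unbounded, and $\gamma\in I_v$. By Lemma 1 (2), $v$ is trivial on
$\bK_N\supset\bK_M$. As $\mu$ is \'etale,
$$I_v\subset\Gamma_\Lambda:=\Gal(\bK/K_{\cP}\bK_N)\subset\Gamma_1.$$
We claim that $\gamma$ fixes each $\tau\in V_j$, $j\ne1$. Put
$\zeta=\gamma\tau-\tau\in V_1$. If $v$ is trivial on $K_{M_j}$, then
$\gamma\in\Gamma_j$, so $\zeta\in V_1\cap V_j=0$. Otherwise $\tau$ is
bounded and $\zeta$ is small. Since $\gamma(j)\ne1$, $\zeta$ commutes
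with $V_1$, and Lemma 1 (3) gives $\zeta=0$.

Projective and affine spaces are simply connected. So by $(*)$ and the
claim, $\Gamma_\Lambda$ fixes $V_j$ for $j\ne1$. Thus $V_j$ is
single-valued and holomorphic along the closure of a general leaf of
$\cG_1$. It preserves $\cG_1$, since it commutes with $V_1$. Therefore
its local flows carry these leaves to one another by projective
isomorphisms. In the affine case they preserve the hyperplane
$\{x_0=0\}$, which by (1) and $(*)$ is the only divisor of $\Lambda$
along which $V_1$ is bounded.

Moreover, $\Gamma_\Lambda$ has no non-zero invariant in $V_1$. If it
had, the conjugates of the invariant subspace would span $V$. At a
place where one of these conjugates is unbounded, the inertia group
fixes it and, by the claim, fixes all the others. This contradicts
Lemma 3. So the elements of $V_1$ have trace zero along $\Lambda$.

\medskip
For the rest of the proof, suppose that $K_{\cP}/K$ is ramified at a
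place $v_0$. Then some $\gamma_0\in I_{v_0}$ has $\gamma_0(1)\ne1$.
Since $\mu$ is \'etale, $v_0$ is non-trivial on $K_M$. By Lemma 1,
$$\tau\mbox{ is bounded and }\tau-\gamma_0\tau\mbox{ is small at }v_0
\quad\mbox{for all }\tau\in V_1. \eqno(2)$$

{\it Step 4. Lifting to the vector space $L$.} We claim that each
$\tau\in V_1$ has a lift $\hat\tau$ to $L$, of trace zero, whose
coefficients are integral over $\bK_N[L]$ and homogeneous of degree
one, and such that for every linear form $\ell\ne0$,
$$|\hat\tau(\ell)/\ell|\le1
\quad\mbox{at each place where $V_1$ is bounded.} \eqno(3)$$
In the affine case use (1). Then $\hat\tau(x_0)=0$, so
$\hat\tau(\ell)/\ell=\tau(g)/g$ for $g=\ell/x_0$.

In the projective case, let $A$ be an ample line bundle on $Y$,
$\omega$ a K\"ahler form in its class, and $\tilde X$ an equivariant
resolution of $X$. The obstruction to lifting $\sigma\in V$ to the
pull-back of the Atiyah bundle of $A$ is the class of
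$\iota_\sigma\omega$ in $H^1(\tilde X,\cO)$. Represent it by the
complex conjugate of a holomorphic 1-form $\eta_\sigma$.

Let $\tau\in V_1$ and $j\ne1$. By Step 3, $\tau$ is fixed by
$\Gamma_j$, and so is $\eta_\tau$. Since projective space has no
holomorphic 1-forms, $\eta_\tau$ vanishes on $\mathcal{T}_j$. By (2),
the function $\eta_\tau(\tau)=\eta_\tau(\tau-\gamma_0\tau)$ has
absolute value $<1$ at $v_0$. Its conjugates over $K_{\cP}$ are of the
same form, so its trace $\phi\in K_{\cP}$ also has $|\phi|<1$ at $v_0$.
On the other hand $\eta_\tau(\tau)$ is locally square integrable over
$Y$. Hence $\phi$ is regular on $\cP$, and $\phi\in K_M$. At the places
non-trivial on $K_M$, the space $V_1$ is bounded, so $|\phi|\le1$. Thus
$\phi$ is constant, and $\phi=0$. With $n=\dim Y$, we get
$$0=\int_{\tilde X}\eta_\tau(\tau)\,\omega^n
=n\int_{\tilde X}\eta_\tau\wedge\bar\eta_\tau\wedge\omega^{n-1}.$$
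So $\eta_\tau=0$. By irreducibility all of $V$ lifts to $A$, and by
averaging we can choose the lifts $\tilde\sigma$ linearly and
equivariantly. As $A$ restricts to $\cO(d)$ on $\Lambda$ with $d>0$,
the lift $\tilde\tau$ defines $\hat\tau$. At a given place write
$\ell^d=gs$, with $s$ a local generator of $A$ and $g\in\bK$. Then
$d\,\hat\tau(\ell)/\ell=\tau(g)/g+\tilde\tau(s)/s$, which proves (3).

In both cases the trace of $\hat\tau$ is zero by Step 3. By $(*)$:

\medskip
$(**)$ {\it A non-zero linear form on $L$ killed by all $\hat\tau$
exists only in the affine case, and is a multiple of $x_0$.}

\medskip
{\it Step 5. A quotient of $\Lambda$ on which the other $V_j$ act
trivially.} Let $\fl'$ be the Lie algebra generated by the $V_j$,
$j\ne1$, and $K'\subset\bK$ its field of constants. It spans
$\sum_{j\ne1}\cG_j$. The leaves of this foliation are algebraic, being
swept out by chains of leaves of the $\cG_j$. Choose a frame
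$\tau_1,\dots,\tau_m\in V_1$ of $\cG_1$. The vector fields $\zeta$
tangent to $\cG_1$ and commuting with $\fl'$ are the $K'$-linear
combinations of the $\tau_a$. From this description, such a $\zeta$
commutes with $\gamma\zeta$ whenever $\gamma(1)\ne1$.

Let $\mathfrak{c}$ consist of the elements of $\bK_N\cdot\fl'$ which
kill $\bK_N$. By Step 3, it is a Lie algebra of projective vector
fields on $\Lambda$. Let $G\subset\mathrm{SL}(L)$ be the smallest
algebraic subgroup whose Lie algebra contains $\mathfrak{c}$. Like
$\mathfrak{c}$, the Lie algebra of $G$ commutes with $V_1$, kills $K'$,
and is normalized by $\fl'$. It also commutes with the $\hat\tau$,
since a lift of trace zero is unique.

Suppose the unipotent radical of $G$ is non-trivial, and let
$\mathfrak{z}$ be the Lie algebra of its center. The distribution
spanned by $\mathfrak{z}$ is preserved by $\fl'$. So its reduced
echelon basis in the frame $\tau_a$ has coefficients in $K'$. Let
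$\zeta$ be a member of this basis. It commutes with $\fl'$ and with
$\mathfrak{z}$. Hence it is a combination of elements of
$\mathfrak{z}$ with coefficients killed by $\mathfrak{z}$, and so is
additive. Its conjugates $\gamma\zeta$ with $\gamma(1)=1$ have the same
form, so they commute with it. This contradicts Lemma 2. Thus $G$ is
reductive.

We make the following observation. Let $Q$ be a quotient of $L$ such
that $\fl'$ acts on $\PP(Q)$ and $G$ acts trivially on it. Then {\it
$\PP(Q)$ has homogeneous coordinates whose ratios lie in $K'$.} Indeed,
in the bundle over $N$ with fiber $\PP(Q)$, the leaves of $\fl'$ are
algebraic and generically finite over the leaves in $N$. So a dense set
of points of $\PP(Q)$ over $\bK_N$ is given by multisections which are
unions of leaves. Choose a projective frame among them. Since $\fl'$
acts projectively and preserves the frame, it kills the corresponding
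coordinate ratios.

Suppose $G$ is trivial and we are in the affine case. Apply the
observation to $Q=L$. We may take $x_0$ to be one of the coordinates.
Then $x_0\,\partial/\partial x_1$ is additive and commutes with $\fl'$.
Its conjugates with $\gamma(1)=1$ are again translations of
$\Lambda\setminus\{x_0=0\}$. This contradicts Lemma 2.

In the remaining cases, we claim that there is a quotient $Q\ne0$ as in
the observation, to which all $\hat\tau$ descend, and with
$x_0\notin Q^*$ in the affine case. If $G$ is trivial, take $Q=L$.
Otherwise choose a generic one-parameter subgroup of a maximal torus of
$G$. Of its highest and lowest weight spaces in $L^*$, at least one
does not contain $x_0$. Call it $Q^*$, and call its weight $\chi$. For
$\ell\in Q^*$, the $r$-th symmetric function of the branches of
$\hat\tau(\ell)$ is a form of degree $r$ and weight $r\chi$. So it lies
in $S^rQ^*$, and $\hat\tau$ descends to $Q$. By $(**)$, some
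$\hat\tau(\ell)$ is non-zero. Having trace zero, it is ramified along a
prime divisor of $\Lambda$, whose equation is a polynomial in $Q^*$.
The connected group $G$ preserves each branch divisor of $V_1$. So the
Weyl group cannot move $Q^*$ to a different weight space. Hence the
extreme weight $\chi$ is a character of $G$, and $Q^*$ is its isotypic
component. It is therefore preserved by $\fl'$, which proves the claim.
By $(**)$ and the vanishing of traces, $\dim Q\ge2$.

\medskip
{\it Step 6. The contradiction.} Let $x_1,\dots,x_l$ be coordinates on
$Q$ with ratios in $K'$. They give $Q$ a structure over the
algebraically closed field $k=K'\cap\bK_N$. Since $V_1$ commutes with
$\fl'$, the multivalued fields which it induces on $\PP(Q)$ are defined
over $k$. By uniqueness, so are their lifts of trace zero. We now work
over $k$. For $\tau$ in a basis of $V_1$, take the elementary symmetric
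functions of the branches of $\tau$ on $\PP(Q)$. Together they form a
point $\Pi$ of a finite sum of $\mathrm{PGL}(Q)$-modules
$H^0(\PP(Q),S^rT)$. Let $J$ be an invariant polynomial on this sum,
with complex coefficients and without constant term. We show that
$J(\Pi)\in k$ is zero.

Let $v$ be a place non-trivial on $k$. Then $V_1$ is bounded at $v$.
Restrict $v$ to $\overline{k(\PP(Q))}$, and extend it to
$\overline{k(Q)}$ as a Gauss valuation with $|x_1|=1$. A non-trivial
restriction of a divisorial valuation is divisorial, so we are in the
setting of Lemma 6. By (3), all branches of $\hat\tau$ have norm at
most 1. The norm on $Q$ is defined over a discretely valued subfield,
so it has an orthonormal basis. By Lemma 6 (1), $\Pi$ is integral in
this basis, and $|J(\Pi)|\le1$. The inequality is obvious at the places
trivial on $k$. So $J(\Pi)\in\C$.

Now do the same at $v_0$. If $v_0$ is trivial on $k$, first extend
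scalars to $\overline{k(s)}$, using the Gauss valuation with $|s|$ an
element $<1$ of the value group. For $\tau\in V_1$, the field
$\gamma_0\tau$ kills $k(\PP(Q))\subset K'$. So by (2), $\tau$ is small
on $k(\PP(Q))$. This and (3) are the hypotheses of Lemma 6 (2), with
$\lambda=\hat\tau(x_1)/x_1$. Thus in an orthonormal basis the values of
$\hat\tau$ reduce to radial vectors, and $\Pi$ reduces to zero. Hence
$|J(\Pi)|<1$, and $J(\Pi)=0$.

By the Hilbert-Mumford criterion, there are new coordinates $x_j$ on
$Q$ and a monomial valuation in them, trivial on $k$, for which $V_1$
is small on $k(\PP(Q))$. Let $|x_1|$ be the least of the $|x_j|$. Fix
$\tau\in V_1$. Let $h^1,\dots,h^N$ be the branches of $\hat\tau$, and
put $\lambda_j^\nu=h^\nu(x_j)/x_j$. Then
$|\lambda_j^\nu-\lambda_1^\nu|<1$.

Suppose $\kappa:=\max_\nu|\lambda_1^\nu|\ge1$. The part of absolute
value $\kappa^r$ of the $r$-th symmetric function of the
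$\lambda_j^\nu$ is independent of $j$. It is a form of degree $r$
divided by $x_j^r$ for every $j$, so it is a constant. Thus $\kappa=1$,
and the $\lambda_1^\nu$ have constant residues. So whatever $\kappa$
is, we have $\kappa\le1$ and $|\lambda_1^1-c|<1$ for some $c\in k$. The
form $\prod_\nu(h^\nu(x_1)-cx_1)$ has degree $N$ and absolute value
less than $|x_1|^N$. It is therefore zero. So $\hat\tau(x_1)=cx_1$, and
$c=0$ because the trace vanishes. This holds for all $\tau\in V_1$,
which contradicts $(**)$. $\Box$

\medskip
We can now finish the proof of Theorem 1. In both propositions, a
finite \'etale cover of $Y$ has a fibration on whose generic fiber a
non-trivial connected linear algebraic group acts faithfully. If this
group is unipotent, the cover is ruled. Otherwise it contains a
non-trivial torus defined over the function field of the base, and the
rational quotient by this torus ([R]) is a torus fibration.

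\section{Proof of Theorem 2}

Suppose that $\dim Y=3$, that $Y$ is not target rigid, and that no
finite \'etale cover of $Y$ is ruled. We use the notation of Section 3
and the fibration and group obtained at its end.

Suppose the base has dimension at most 1. Over its function field,
every connected linear group has a Borel subgroup and only trivial
torsors ([S, III.2]). So either the group contains the additive group,
or it is a torus birational to the generic fiber. This torus is split
or has dimension 2, so it is rational ([V, 4.9]). Either way the cover
is ruled. Thus the base is a surface, and the generic fiber is a conic
without a rational point.

\medskip
{\it The case of Proposition 2.} Replace $Y$ by the \'etale cover, so
that $K=K_{\cP}$ and $p=1$. In the affine case $\PP(U_1)$ would be a
rational point, so we are in the projective case. For $\tau$ in a basis
of $V_1$, the elementary symmetric functions of its conjugates over $K$
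are binary forms of degrees $2r$ on the conic. Let $\Pi$ be the
collection of these forms. By $(*)$, there is no point at which each
vanishes to order at least $r$. Hence $\Pi$ is stable for
$\mathrm{PGL}_2$.

A place non-trivial on $K_M$ is the Gauss valuation of some coordinate
on the conic over $\bK_M$. As $V_1$ is bounded there, $\Pi$ is integral
in that coordinate. So the invariants of $\Pi$ are constants, and $\Pi$
is equivalent over $\bK_M$ to a stable point $\Pi^0$ defined over $\C$.
The coordinates $x$ in which $\Pi=\Pi^0$ form a finite $\Gamma$-stable
subset of $\bK$. Any two differ by an element of $\mathrm{PGL}_2(\C)$.

The action on the stable locus is proper. So each place non-trivial on
$K_M$ is the Gauss valuation of such an $x$. The residue of $x$ is then
non-constant, and therefore the inertia group fixes $x$. At the places
trivial on $K_M$, the whole field $K\bK_M$ is unramified. Thus $K(x)$
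is the function field of an \'etale cover of $Y$. It lies between
$K_M(x)$ and $\bK_M(x)$, so it is a rational function field in $x$ over
a finite extension of $K_M$. This is a contradiction.

\medskip
{\it The case of Proposition 1.} The general fibers of $q$ are the
members of $\cK$. Let $\alpha\ne0$ be the class of the generic fiber in
$\mathrm{Br}(K_W)$.

\medskip
{\bf Lemma 7} {\it If $V$ is unbounded at a place $v$, then $\alpha$ is
unramified at $v|_{K_W}$.}

\medskip
{\it Proof}. We may assume that the divisor $D\subset Y$ under $v$ does
not dominate $W$. Choose an unbounded $\sigma\in V$ which is an
eigenvector of $I_v$. The coordinates in the proof of Lemma 1 (3) can
then be chosen equivariantly. We get coordinates $(y,z_2,z_3)$ on $Y$
at a general point of $D=\{y=0\}$, with $\sigma=y^\beta\partial_y$ and
$0\le\beta<1$. The flow of $\sigma$ sends fibers of $q$ to fibers, so
nearby points of one fiber reach $D$ at the same time. Thus we may
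assume that the fibers are locally given by fixing $y$ and $z_3$.

For $y\ne0$, these fibers are smooth rational curves disjoint from $B$.
The flow identifies them as $y$ varies, and it preserves $z_2$, so the
identification is independent of the path. We obtain a local
biholomorphism $\psi:\PP^1\times\DD^*\times\DD\to Y$. The branches of
$\sigma$ have bounded length in a metric on $Y$, and $y=0$ is reached
in finite time. So $\psi$ extends continuously, hence holomorphically,
across $y=0$. Its Jacobian is non-zero at one point of this divisor, by
the coordinate description, and so vanishes nowhere. The limit curves
are therefore immersed with trivial normal bundle. They are members of
$\cK$ and cover $D$. Thus the universal $\PP^1$-bundle over $\cK$
extends the conic smoothly over the center of $v|_{K_W}$. $\Box$

\medskip
Put $d=2-\dim S$. By Proposition 1 (1), $d$ is 1 or 2. The general
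fiber of $W\dashrightarrow S$ is a rational curve or a rational
surface. We claim that the geometric generic fiber carries a non-zero
logarithmic $d$-form $\Omega$ having poles only at valuations where
$\alpha$ ramifies.

Let $d=1$. By the theorems of Tsen and Faddeev, $\alpha$ ramifies at
two or more geometric points $a,b$ of the generic fiber $\PP^1$. Take
$\Omega=d\log((x-a)/(x-b))$.

Let $d=2$. Choose a smooth projective model of $W$ on which the
ramification curve $\Delta$ of $\alpha$ has simple normal crossings. It
is non-empty, as $\mathrm{Br}(W)=0$. Blow up the nodes at which the
residues of $\alpha$ are unramified. By [AM], each component of
$\Delta$ then has a connected double cover branched exactly at the
nodes on it. So every rational component contains at least two nodes,
and $h^0(K_W+\Delta)=h^1(\cO_\Delta)>0$, where $K_W$ here denotes the
canonical divisor. A section $\Omega$ can have poles only at components
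of $\Delta$ and at monomial valuations at its nodes. At a node $\alpha$
is \'etale locally the quaternion symbol of the two local equations, so
it ramifies at all these valuations. This proves the claim.

Let $\sigma_1,\dots,\sigma_d\in V$. By Lemma 7, at each place trivial
on $K_S$, either $V$ is bounded or $q^*\Omega$ has no pole. In both
cases $|\Omega(\sigma_1,\dots,\sigma_d)|\le1$. So this function lies in
$\bK_S$. Now take a place $v$ as in Lemma 3. It is trivial on $K_S$ by
Lemma 1 (2), and $q^*\Omega$ has no pole there. Choose
$\tau=\gamma\sigma-\sigma\ne0$ with $\gamma\in I_v$ and $\sigma\in V$.
As a section of $f^*T(Y)$, $\tau$ vanishes along the divisor determined
by $v$. Hence $\Omega(\tau,\sigma_2,\dots,\sigma_d)=0$.

For $d=1$ this contradicts the faithfulness of $V$ on $\bK_W$. For
$d=2$, irreducibility gives $\Omega(V,V)=0$. Then $V$ spans a
distribution of rank one on $W$, and so does $\fl$. This is impossible,
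since $S$ is a point and $\fl$ spans $T(Y)$. Theorem 2 follows.

\bigskip
{\bf References}

\medskip
[A] Araujo, C.: Rational curves of minimal degree and characterizations
of projective spaces. Math. Ann. {\bf 335} (2006) 937-951. Numbering as
in arXiv:math/0410584

[AM] Artin, M. and Mumford, D.: Some elementary examples of unirational
varieties which are not rational. Proc. London Math. Soc. {\bf 25}
(1972) 75-95

[BCHM] Birkar, C., Cascini, P., Hacon, C. and McKernan, J.: Existence
of minimal models for varieties of log general type. J. Amer. Math.
Soc. {\bf 23} (2010) 405-468

[BM] Bogomolov, F. and McQuillan, M.: Rational curves on foliated
varieties. {\it Foliation Theory in Algebraic Geometry.} Springer
(2016) 21-51

[FH] Fu, B. and Hwang, J.-M.: Classification of non-degenerate
projective varieties with non-zero prolongation and application to
target rigidity. Invent. math. {\bf 189} (2012) 457-513

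[H1] Hwang, J.-M.: Rigidity of surjective holomorphic maps to
Calabi-Yau manifolds. arXiv preprint (2004)

[H2] Hwang, J.-M.: Deformation of holomorphic maps onto Fano manifolds
of second and fourth Betti numbers 1. Ann. Inst. Fourier {\bf 57}
(2007) 815-823

[H3] Hwang, J.-M.: Deformation of holomorphic maps onto the blow-up of
the projective plane. Ann. Sci. \'Ec. Norm. Sup. {\bf 40} (2007)
179-189

[H4] Hwang, J.-M.: Unobstructedness of deformations of holomorphic maps
onto Fano manifolds of Picard number 1. arXiv:0908.2009

[HKP] Hwang, J.-M., Kebekus, S. and Peternell, T.: Holomorphic maps
onto varieties of non-negative Kodaira dimension. J. Alg. Geom.
{\bf 15} (2006) 551-561

[HM1] Hwang, J.-M. and Mok, N.: Finite morphisms onto Fano manifolds of
Picard number 1 which have rational curves with trivial normal bundles.
J. Alg. Geom. {\bf 12} (2003) 627-651

[HM2] Hwang, J.-M. and Mok, N.: Birationality of the tangent map for
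minimal rational curves. Asian J. Math. {\bf 8} (2004) 51-64

[HP] Hwang, J.-M. and Peternell, T.: Holomorphic maps onto K\"ahler
manifolds with non-negative Kodaira dimension. arXiv:math/0610514

[K1] Koll\'ar, J.: {\it Rational Curves on Algebraic Varieties.}
Springer (1996)

[K2] Koll\'ar, J.: {\it Lectures on Resolution of Singularities.}
Princeton University Press (2007)

[KP] Kebekus, S. and Peternell, T.: A refinement of Stein factorization
and deformations of surjective morphisms. arXiv:math/0508285

[KST] Kebekus, S., Sol\'a Conde, L. and Toma, M.: Rationally connected
foliations after Bogomolov and McQuillan. J. Alg. Geom. {\bf 16} (2007)
65-81

[KSW] Kalka, M., Shiffman, B. and Wong, B.: Finiteness and rigidity
theorems for holomorphic mappings. Mich. Math. J. {\bf 28} (1981)
289-295

[L] Lazarsfeld, R.: A Barth-type theorem for branched coverings of
projective space. Math. Ann. {\bf 249} (1980) 153-162

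[M] Matsumura, H.: On algebraic groups of birational transformations.
Atti Accad. Naz. Lincei Rend. {\bf 34} (1963) 151-155

[O] Ohsawa, T.: On the extension of $L^2$ holomorphic functions II.
Publ. RIMS {\bf 24} (1988) 265-275

[R] Rosenlicht, M.: Some basic theorems on algebraic groups. Amer. J.
Math. {\bf 78} (1956) 401-443

[S] Serre, J.-P.: {\it Galois Cohomology.} Springer (1997)

[V] Voskresenskii, V. E.: {\it Algebraic Groups and Their Birational
Invariants.} Amer. Math. Soc. (1998)
\end{document}
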